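\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ub}{\overline U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\title{Uniform Bounds and Zero Relaxation Limit for Quasilinear
Dissipative Systems with One Conservation Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasilinear hyperbolic and hyperbolic-parabolic relaxation systems with
one conserved quantity, in any space dimension. We prove that constant equilibria
are stable for all times under small perturbations which need not decay at
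infinity. No monotonicity or invariant region is assumed. We then show that, for
data of small amplitude and for an arbitrary equilibrium flux, the zero relaxation
limit is the Kruzhkov entropy solution, globally in time. For the
multidimensional Jin-Xin model with large relaxation speed this holds for data of
any size. The proofs combine energy estimates of Shizuta-Kawashima type with a
positivity argument based on the diffusive part of the Green function.
\end{abstract}

\section{Introduction}

This paper deals with the limit $\eps\to0$, beyond the formation of shocks, for
systems of the form
\begin{equation}\label{sys}
\partial_tU+\sum_{j=1}^nA_j(U)\partial_{x_j}U
=\eps\,\mathcal D\Delta U+\frac1\eps G(U),\qquad x\in\R^n,
\end{equation}
whose equilibria form a curve $\kappa\mapsto\Ub(\kappa)$. The matrix $\mathcal D$
acts on some of the unknowns, possibly none. The main example is the hyperbolic
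relaxation system
\begin{equation}\label{relax}
\left\{\begin{array}{l}
\partial_tu+\nabla\cdot F(u,v)=0,\\[2mm]
\partial_tv+\nabla\cdot F_2(u,v)=\eps^{-1}G_2(u,v),
\end{array}\right.
\end{equation}
where $u$ is a scalar and $v$ has any number of components. Formally $U=(u,v)$
approaches $\Ub(u)$, and $u$ solves
\begin{equation}\label{scl}
\partial_tu+\nabla\cdot f(u)=0,\qquad f(u)=F(\Ub(u)).
\end{equation}
The problem, which goes back to Liu \cite{Liu} and to Chen, Levermore and Liu
\cite{CLL}, is to decide whether the natural stability conditions force
convergence to the entropy solution of Kruzhkov \cite{Kr}. Two things are needed:
an $L^\infty$ bound independent of $\eps$, and the whole family of entropy
inequalities. One entropy is not enough in general, as the undercompressive shocks
of diffusive-dispersive equations show \cite{JMS}.

As long as the limit is smooth, convergence was proved for general systems by Yong
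\cite{Yo1}. The results that allow shocks use some special structure. In
\cite{CLL}, compensated compactness is applied to $2\times2$ systems in one
dimension, for solutions which are a priori bounded. Natalini \cite{Na1} treated
the one dimensional model of Jin and Xin \cite{JX} by monotonicity, and Serre
\cite{Se} and Bianchini \cite{Bi} studied the same model for systems. In several
dimensions, convergence is known for monotone semilinear models, such as those of
Natalini \cite{Na2} and of Katsoulakis and Tzavaras \cite{KT}. The original
Jin-Xin model is not monotone when $n\ge2$. For it, Hwang and Tzavaras \cite{HT}
obtained compactness for nondegenerate fluxes by velocity averaging. To our
knowledge, neither the uniform bound nor the identification of the limit was known
for this model, or for general quasilinear systems \eqref{relax}, even at small
amplitude.

For fixed $\eps$ there is instead a general theory. Hanouzet and Natalini
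\cite{HN} and Yong \cite{Yo2} proved that entropy dissipation and the
Shizuta-Kawashima condition \cite{SK} give global smooth solutions for data which
are small in $H^s$. Their decay is described in \cite{BHN}. For Besov spaces and
diffusive limits we refer to \cite{CD}, and for damped gas dynamics with different
states at infinity to \cite{ES}. This theory does not reach the limit \eqref{scl}.
Indeed, the scaling which sets $\eps=1$ turns a fixed datum into $U_0(\eps x)$,
whose $H^s$ norm grows like $\eps^{-n/2}$. One needs stability under perturbations
which are only bounded. For parabolic wave trains a result of this kind is due to
de Rijk \cite{dR}, and it exploits the decay of derivatives. Here no such decay is
available, because the profiles of weak shocks are among the admissible data.

We solve the problem for data of small amplitude, in every dimension. Theorem
\ref{global} gives stability in the uniformly local space $H^s_\ul$, hence the
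uniform bound. Theorem \ref{limit} gives convergence to the Kruzhkov solution, with
no convexity or nondegeneracy assumption on $f$ and with ill-prepared data. Both
apply to every system \eqref{relax} in the class of \cite{HN}. For the Jin-Xin
model, Theorem \ref{JXthm} removes the smallness of the data when the relaxation
speed is large.

Our energy estimates adapt the method of Di Russo and Sepe \cite{DS} for a model of
vasculogenesis. They handle the hyperbolic and the parabolic equations separately,
each with its own tools: Shizuta-Kawashima estimates for the first, and the gain of
a derivative in the second to control the coupling. They then use the splitting of
the Green function from \cite{BHN} into a diffusive and a damped part. We follow
this scheme, with weights, to control high derivatives. The conserved component is regarded as an approximate
solution of a heat equation, and the parabolic tools we apply to it are positivity
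and a Harnack inequality.

The new point is that this approximate maximum principle can be made exact. We show
that a positive solution with small logarithmic gradient keeps both properties
forever, provided that it stays small and that the nonlinearity is quadratic. Where
the solution has size $e^{-h}$, it follows the linear system for a time
proportional to $h$, and this is long enough for the Harnack inequality to improve
the gradient bound. Constant equilibria therefore act as barriers. The same fact
lets us write $u-\kappa$ as the difference of two positive densities which
annihilate each other, and this produces the entropy inequalities.

Section 2 presents the models, and Section 3 states the assumptions and checks
them. The uniform bound is proved in Section 4 and the convergence in Section 5.

\section{Modeling Background}

Relaxation terms describe internal variables which return to local equilibrium in
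a short time $\eps$. We keep three families of models in mind.

The first consists of the systems \eqref{relax} which are compatible with
thermodynamics in the sense of \cite{HN}. Placing an equilibrium at the origin,
this means that there is an entropy $\mathcal E$ with $\mathcal E''>0$ and
$\nabla\mathcal E(0)=0$, such that
\begin{equation}\label{diss}
G_2(U)=-\mathcal B(U)\,\nabla_v\mathcal E(U),\qquad
\mathcal B(0)+\mathcal B(0)^t>0 .
\end{equation}
The Shizuta-Kawashima condition (SK) asks that no eigenvector of
$\sum_je_jA_j(0)$, $|e|=1$, lies in $\ker G'(0)$. Isentropic gas dynamics with
friction is the classical example.

The second is the model introduced in \cite{JX} for numerical purposes,
\begin{equation}\label{JX}
\left\{\begin{array}{l}
\partial_tu+\nabla\cdot v=0,\\[2mm]
\partial_tv+\Lambda^2\nabla u=\eps^{-1}(f(u)-v),
\end{array}\right.
\end{equation}
where $\Lambda>0$ is the relaxation speed. Its principal part is the wave
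equation, which has no $L^\infty$ estimate when $n\ge2$.

The third is the model of vasculogenesis studied in \cite{DS},
\begin{equation}\label{vasc}
\left\{\begin{array}{l}
\partial_t\rho+\nabla\cdot v=0,\\[2mm]
\partial_tv+\nabla\cdot(v\otimes v/\rho)+\nabla\pi(\rho)
=-\alpha v+\mu\rho\nabla\phi,\\[2mm]
\partial_t\phi=D\Delta\phi+a\rho-b\phi,
\end{array}\right.
\end{equation}
with positive constants $\alpha,\mu,D,a,b$. Here $\rho$ and $v$ are the density and
the momentum of the cells, $\pi$ is the pressure and $\phi$ is a chemical signal.
Decaying perturbations of constant states are treated in \cite{DS,CHS}. Theorem
\ref{global} also covers a layer of cells which fluctuates over the whole
substrate.

\section{System Properties}

We write $U=(V,\phi)$, where the parabolic unknown $\phi$ may be absent. The
coefficients are smooth near the origin, and
\[
A_j=\begin{pmatrix}A_j^{11}&A_j^{12}\\0&A_j^{22}\end{pmatrix},\qquad
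\mathcal D=\begin{pmatrix}0&0\\0&D\end{pmatrix},\qquad
G'(0)=\begin{pmatrix}G^{11}&G^{12}\\G^{21}&G^{22}\end{pmatrix},
\]
with $D$ constant, symmetric and positive definite. Let
$A(e)=\sum_je_jA^{11}_j(0)$. Our assumptions are the following.
\begin{description}
\item[(H1)] There is a smooth symmetric positive definite matrix $S(U)$ such that
all the $S(U)A_j^{11}(U)$ are symmetric. Moreover $X\cdot S(0)G^{11}X<0$ for every
real eigenvector $X$ of $A(e)$, $|e|=1$.
\item[(H2)] There is a smooth curve with $G(\Ub(\kappa))=0$, $\Ub(0)=0$ and
$\Ub'(0)\ne0$. The eigenvalue $0$ of $G'(0)$ is algebraically simple, and the
other eigenvalues have negative real part.
\item[(H3)] For $\xi\in\R^n\setminus\{0\}$ the eigenvalues of
$G'(0)-i\sum_j\xi_jA_j(0)-|\xi|^2\mathcal D$ have negative real part. For small
$\xi$ this real part is at most $-c|\xi|^2$, with $c>0$.
\end{description}
In Section 5 we also use
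\begin{description}
\item[(H4)] The equation for the first component $u$ of $V$ is
$\partial_tu+\nabla\cdot F(U)=0$.
\end{description}

\subsection{The Shizuta-Kawashima Condition}

Assumption (H1) is a form of (SK) which does not require an entropy. It provides a
compensating matrix by a known formula, see \cite{SK,Hu}. Normalize $S(0)=I$ by a
linear change of $V$, and let $B=-\frac12(G^{11}+(G^{11})^t)$. If
$A(e)=\sum_ia_i\Pi_i$ is the spectral decomposition, then
$K=\sum_{i\ne j}2(a_i-a_j)^{-1}\Pi_iB\Pi_j$ is skew-symmetric, and
\[
B+\tfrac12(KA(e)-A(e)K)=\sum_i\Pi_iB\Pi_i>0 .
\]
The left-hand side stays positive for the same $K$ and nearby $e$. By compactness
there is a bounded measurable family of real skew-symmetric matrices $K(e)$ with
\begin{equation}\label{comp}
B+\tfrac12\big(K(e)A(e)-A(e)K(e)\big)\ge cI,\qquad |e|=1 .
\end{equation}

\subsection{Verification for the Models}

\begin{lemma}\label{models}
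Assumptions (H1)--(H4) hold for
\begin{description}
\item[(i)] system \eqref{relax}, under \eqref{diss} and (SK);
\item[(ii)] system \eqref{JX} with $f(0)=0$, if $|f'(0)|<\Lambda$;
\item[(iii)] system \eqref{vasc} around $(\overline\rho,0,a\overline\rho/b)$, if
$b\pi'(\overline\rho)>a\mu\overline\rho>0$.
\end{description}
\end{lemma}

\begin{proof}
(H4) is clear in all cases.

(i) Take $S=\mathcal E''$. Then $G'(0)=-\mathrm{diag}(0,\mathcal B(0))S(0)$, so
\[
\mathrm{Re}\,\langle S(0)G'(0)X,X\rangle\le-c|G'(0)X|^2 ,
\]
and (H1) follows from (SK). The equilibria form the curve
$\nabla_v\mathcal E=0$, and the matrix $-\mathcal B(0)\mathcal E_{vv}(0)$ is stable,
with Lyapunov matrix $\mathcal E_{vv}(0)$. This gives (H2). By (SK) and
compactness, $|G'(0)X|+|(A(e)-\lambda')X|\ge c|X|$ for all $|e|=1$ and
$\lambda'\in\mathbb C$. Hence $G'(0)X-i|\xi|A(e)X=\lambda X$ implies
$|G'(0)X|\ge c|\xi||X|/(1+|\xi|)$, and then
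$\mathrm{Re}\,\lambda\le-c|\xi|^2/(1+|\xi|)^2$.

(ii) By scaling let $\Lambda=1$, and take $S=I$. The form in (H1) is
$u\,f'(0)\cdot v-|v|^2$. It is negative on the eigenvectors $(1,\pm e)$ and
$(0,v)$, $v\perp e$. (H2) is immediate. The eigenvalues in (H3) are $-1$, with
multiplicity $n-1$, and the roots of
$\lambda^2+\lambda+if'(0)\cdot\xi+|\xi|^2$. No root is imaginary if $\xi\neq0$.
For small $\xi$ one root is close to $-1$, and the other has real part
$(f'(0)\cdot\xi)^2-|\xi|^2+O(|\xi|^3)$. So (H3) follows by continuity.

(iii) The hyperbolic block is damped gas dynamics, which is covered by (i), and
$G'(0)$ has eigenvalues $0,-\alpha,-b$. The eigenvalues in (H3), apart from
$-\alpha$, solve
\[
(\lambda^2+\alpha\lambda+\pi'(\overline\rho)|\xi|^2)(\lambda+b+D|\xi|^2)
=a\mu\overline\rho|\xi|^2 .
\]
They are stable for $\xi\ne0$ by the Routh-Hurwitz criterion, and the small one is
$-(b\pi'(\overline\rho)-a\mu\overline\rho)|\xi|^2/(\alpha b)+O(|\xi|^4)$.
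\end{proof}

\subsection{The Linearized System}

The scaling $(t,x)\mapsto(t/\eps,x/\eps)$ reduces \eqref{sys} to $\eps=1$, which we
assume unless otherwise stated. Fix a small $\kappa$ and write $\Ub=\Ub(\kappa)$.
The vector $r=\Ub'(\kappa)$ spans $\ker G'(\Ub)$. Let $\ell$ be the left null
vector with $\ell r=1$, and let $\gamma_j=\ell A_j(\Ub)r$. The function
\[
W(t,x)=U(t,x+\gamma t)-\Ub(\kappa)
\]
solves
\begin{equation}\label{W}
\partial_tW=LW+N(W),
\end{equation}
where $L=E(\nabla)$ and
\begin{align*}
E(\zeta)&=G'(\Ub)-\sum_j\zeta_j\big(A_j(\Ub)-\gamma_j\big)
+(\zeta\cdot\zeta)\,\mathcal D,\qquad\zeta\in\mathbb C^n,\\
N(W)&=G(\Ub+W)-G'(\Ub)W-\sum_j\big(A_j(\Ub+W)-A_j(\Ub)\big)\partial_{x_j}W .
\end{align*}
For small $\zeta$ the matrix $E(\zeta)$ has a simple eigenvalue $\lambda(\zeta)$
near zero, with projector $\Pi(\zeta)$. Both are analytic, and real for real
$\zeta$. By the choice of $\gamma$,
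\begin{equation}\label{lambda}
\lambda(\zeta)=\zeta\cdot Q\zeta+O(|\zeta|^3),\qquad \Pi(\zeta)=r\ell+O(|\zeta|).
\end{equation}
The symmetric matrix $Q$ is positive definite for $\kappa=0$ by (H3), hence for
all small $\kappa$.

\section{The Global Existence of Smooth Solutions}

Fix an integer $s>n/2+2$. Let $B_x$ be the unit ball centered at $x$, and set
\[
[Y]_j(x)=\|Y\|_{H^j(B_x)},\qquad [Y]=[Y]_{s-1},\qquad
\|Y\|_{H^j_\ul}=\sup_x\,[Y]_j(x).
\]

\begin{theorem}\label{global}
Assume (H1)--(H3) and let $\eps=1$. There are $\sigma_0,C>0$ such that, if
$\|U_0\|_{H^s_\ul}\le\sigma_0$, then \eqref{sys} has a unique classical solution
\[
U\in L^\infty([0,\infty),H^s_\ul)\cap C([0,\infty),H^{s-1}_\loc)
\]
with $U(0)=U_0$, and
\[
\|U(t)\|_{H^s_\ul}\le C\|U_0\|_{H^s_\ul}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

The proof needs energy estimates, estimates of the Green function and a positivity
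lemma, which we give in this order.

\begin{rmk}\label{unif}
The letters $c,C$ denote positive constants which may vary and are uniform for
small $\kappa$. In Sections 4 and 5 we use $G$ and $\Ub$ only through the
identities $G(\Ub)=0$ and $\Ub(0)=0$, bounds on their derivatives up to order
$s+2$, and the closeness of $G'$ to the matrix for which (H1)--(H3) are assumed.
So the same constants and thresholds serve for all pairs $(G,\Ub)$ in a small
$C^{s+2}$ neighborhood of a given one which satisfy these identities, and (H4)
where it is assumed.
\end{rmk}

\subsection{Weighted Energy Estimates}

Here we adapt the argument of \cite{DS}. The result has the form of the damping
estimates of \cite{MZ}.

\begin{lemma}\label{energy}
There is $\nu>0$ with the following property. Let $|\kappa|\le\nu$, and let
$\psi(x)>0$ satisfy $|\partial^\alpha\psi|\le\nu\psi$ for $1\le|\alpha|\le s+1$. Let
$W$ solve either \eqref{W}, with $\|W(t)\|_{H^s_\ul}\le\nu$, or $\partial_tW=LW$.
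Assume that $Z=\psi W$ is locally bounded in time with values in $H^s$. Then there
is a functional $\mathcal M(t)$, equivalent to $\|Z(t)\|_{H^s}^2$, such that
\[
\frac{d}{dt}\mathcal M+c\,\mathcal M\le C\|Z\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Normalize $S(0)=I$ and write $U=\Ub+W$; in the linear case put $U=\Ub$ in the
coefficients. The computations are justified as usual by Friedrichs mollifiers.
Applying the product and commutator inequalities on each $B_x$ and integrating in
$x$, we have, for $j\le s$ and $|\alpha|\le s$,
\[
\|aY\|_{H^j}\le C\|a\|_{H^s_\ul}\|Y\|_{H^j},\qquad
\|[\partial^\alpha,a]\nabla Y\|_{L^2}\le C\|\nabla a\|_{H^{s-1}_\ul}\|Y\|_{H^s}.
\]
Moreover $G(U)=\widetilde GW$ with $\|\widetilde G-G'(0)\|_{H^s_\ul}\le C\nu$.
Hence the hyperbolic and the parabolic parts of $Z=(Z^1,Z^2)$ solve
\[
\partial_tZ^1+\sum_j\big(A_j^{11}(U)-\gamma_j\big)\partial_{x_j}Z^1=G^{11}Z^1+R^1,
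\qquad \partial_tZ^2=D\Delta Z^2+R^2,
\]
where
\begin{align*}
\|R^1\|_{H^s}&\le C\nu\|Z^1\|_{H^s}+C\|Z^2\|_{H^{s+1}},\\
\|R^2\|_{H^{s-1}}&\le C\|Z^1\|_{H^{s-1}}+C\|Z^2\|_{H^s}.
\end{align*}
The parabolic equation gives
\begin{equation}\label{par}
\frac d{dt}\|Z^2\|_{H^s}^2+c\|Z^2\|_{H^{s+1}}^2
\le C\|Z^1\|_{H^{s-1}}^2+C\|Z^2\|_{H^s}^2 .
\end{equation}
For the hyperbolic one let $Z_\alpha=\partial^\alpha Z^1$ and, with the unitary
Fourier transform,
\[
\mathcal H=\sum_{|\alpha|=s}\int S(U)Z_\alpha\cdot Z_\alpha\,dx
+\sum_{|\alpha|=s}\int|\xi|^{-1}
\big\langle-iK(\xi/|\xi|)\widehat Z_\alpha,\widehat Z_\alpha\big\rangle\,d\xi .
\]
Since $|U|+|\nabla U|+|\partial_tU|\le C\nu$, the derivative of the first sum is at
most
\[
-2\sum_{|\alpha|=s}\int BZ_\alpha\cdot Z_\alpha\,dx
+C\|Z^1\|_{H^s}\big(\nu\|Z^1\|_{H^s}+\|Z^2\|_{H^{s+1}}\big).
\]
For the second sum we freeze $A_j^{11}$ at $0$. The term with $\gamma$ drops out,
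because $K$ is skew-symmetric. The derivative is at most
\begin{multline*}
-\sum_{|\alpha|=s}\int\big\langle(KA-AK)\widehat Z_\alpha,\widehat Z_\alpha
\big\rangle\,d\xi\\
+C\|Z^1\|_{H^s}\big(\nu\|Z^1\|_{H^s}+\|Z^1\|_{H^{s-1}}+\|Z^2\|_{H^{s+1}}\big).
\end{multline*}
For small $\nu$, inequality \eqref{comp} then yields
\begin{equation}\label{hyp}
\frac d{dt}\mathcal H+c\|Z^1\|_{H^s}^2
\le C\|Z^1\|_{H^{s-1}}^2+C\|Z^2\|_{H^{s+1}}^2 .
\end{equation}
Set $\mathcal M=\mathcal H+C'\|Z^2\|_{H^s}^2+C''\|Z\|_{L^2}^2$. For large $C'$,
\eqref{par} absorbs the last term of \eqref{hyp}. The second sum in $\mathcal H$
is bounded by $C\|Z^1\|_{H^s}\|Z^1\|_{H^{s-1}}$, so $\mathcal M$ is equivalent to
$\|Z\|^2_{H^s}$ for large $C''$. Finally
$\frac d{dt}\|Z\|^2_{L^2}\le C\|Z\|_{L^2}\|Z\|_{H^2}$. All the terms left on the
right are of lower order than the dissipated ones, and interpolation with $L^2$
ends the proof.
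\end{proof}

Take $\psi(y)=\exp(-2\beta_0(1+|y-x|^2)^{1/2})$ with a fixed small $\beta_0$, and
note that $\|\psi Y\|^2_{H^j}$ is equivalent to $\int\psi^2[Y]_j^2\,dy$. Let
$\mu,\mu'$ be positive functions of $x$ with $\beta_0$-Lipschitz logarithms, and
let $[W(0)]_s\le\mu$. As long as $\|W\|_{H^s_\ul}\le\nu$, the lemma gives
\begin{align}
[W(t)]_s&\le Ce^{Ct}\mu,\label{grow}\\
[W(t)]_s&\le C(e^{-ct}\mu+\mu')\qquad\text{if }[W]_0\le\mu'\text{ on }[0,t].
\label{damp}
\end{align}
For two solutions bounded in $H^s_\ul$, the $L^2$ estimate with the symmetrizer
$S(U)$ gives
\begin{equation}\label{diff}
\|\psi(U-\widetilde U)(t)\|_{L^2}\le Ce^{Ct}\|\psi(U-\widetilde U)(0)\|_{L^2}
\end{equation}
for every positive $\psi\in L^2$ with $|\nabla\psi|\le\psi$. This proves
uniqueness.

For $U_0\in H^s$ with small values there is a local solution in $C([0,t],H^s)$
\cite[Theorem 2.9]{Ka}. By Lemma \ref{energy} with $\psi=1$, it can be continued as
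long as $\|U\|_{H^s_\ul}\le\nu$. For $U_0\in H^s_\ul$ we cut off the datum, use
\eqref{grow} with $\kappa=0$ and constant $\mu$, and pass to the limit by
\eqref{diff}. Thus, for each $t_*>0$, the solution exists on $[0,t_*]$ and
satisfies \eqref{grow}, provided that $\|U_0\|_{H^s_\ul}$ and $\kappa$ are small
in terms of $t_*$.

\subsection{Estimates of the Green Function}

There are $\theta_0,\xi_0>0$ such that, for $\zeta=\theta+i\xi$ with
$\theta,\xi\in\R^n$, $|\theta|\le\theta_0$, and for small $\kappa$,
\begin{equation}\label{split}
\big|e^{tE(\zeta)}-\mathbf 1_{\{|\xi|\le\xi_0\}}e^{t\lambda(\zeta)}\Pi(\zeta)\big|
\le Ce^{-ct},\qquad t\ge0 .
\end{equation}
For $|\xi|\le\xi_0$ this follows from (H2). For $|\xi|\ge R$, with $R$ large, we
apply Lemma \ref{energy} to the linear system with $\psi=e^{-\theta\cdot x}$. Then
$\partial_t\widehat Z=E(\zeta)\widehat Z$, and the term $C\|Z\|_{L^2}^2$ is
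absorbed if $\widehat Z$ is supported in $\{|\xi|\ge R\}$. For
$\xi_0\le|\xi|\le R$ we use (H3) and compactness, reducing $\theta_0$ and the range
of $\kappa$.

This is the decomposition of \cite{BHN}, at complex frequencies. We need to know
that its diffusive part has a sign in a whole cone $|y|\le c_0t$. This comes from
the saddle point method, as in the theory of large deviations; see \cite{LZ} for
related pointwise bounds. For $|e|\le c_0$, with $c_0$ small, let $\theta=O(|e|)$
be the real solution of $\nabla\lambda(\theta)=e$, and set
\[
I(e)=\theta\cdot e-\lambda(\theta)=\tfrac14e\cdot Q^{-1}e+O(|e|^3)\ge c|e|^2 .
\]
Define
\[
\Gamma(t,y)=\frac{e^{-y\cdot Q^{-1}y/4t}}{(4\pi t)^{n/2}\sqrt{\det Q}},\qquad
g(t,y)=\frac{e^{-tI(y/t)}}{(4\pi t)^{n/2}\sqrt{\det Q}},
\]
and let $P_t$ be the convolution with the heat kernel $\Gamma(t)$.

\begin{lemma}\label{green}
Let $Y\in H^{s-1}$ be supported in $B_y$. If $t\ge1$ and $|y-x|\le c_0t$, then
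\[
\Big\|e^{tL}Y-g(t,y-x)\Big(\int\ell Y\Big)r\Big\|_{H^{s-1}(B_x)}
\le Cg(t,y-x)\Big(\frac1{\sqrt t}+\frac{|y-x|}t\Big)\|Y\|_{H^{s-1}},
\]
where the subtracted term is a constant vector. In the remaining cases
$[e^{tL}Y](x)\le Ce^{-c|y-x|}\|Y\|_{H^{s-1}}$.
\end{lemma}

\begin{proof}
Let $x=0$ and $\widetilde Y(\zeta)=\int e^{-\zeta\cdot(y'-y)}Y(y')\,dy'$. By
Cauchy's theorem, for every $|\theta|\le\theta_0$,
\[
(e^{tL}Y)(x')=(2\pi)^{-n}\int e^{\zeta\cdot(x'-y)}e^{tE(\zeta)}
\widetilde Y(\zeta)\,d\xi .
\]
By Plancherel's theorem, the error in \eqref{split} contributes at most
$Ce^{-\theta\cdot y-ct}\|Y\|_{H^{s-1}}$ in $H^{s-1}(B_0)$. The other part is
\begin{equation}\label{main}
\frac{e^{-\theta\cdot y+t\lambda(\theta)}}{(2\pi)^n}\int_{|\xi|\le\xi_0}
e^{t\lambda(\zeta)-t\lambda(\theta)-i\xi\cdot y}\,
e^{\zeta\cdot x'}\Pi(\zeta)\widetilde Y(\zeta)\,d\xi .
\end{equation}
In the first case choose $\nabla\lambda(\theta)=y/t$. The exponential in front is
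then $e^{-tI(y/t)}$. By \eqref{lambda} the first exponent in the integral is
$-t\,\xi\cdot Q\xi+O(t|\zeta||\xi|^2)$. Since $\theta_0$ and $\xi_0$ are small, its
exponential equals $e^{-t\xi\cdot Q\xi}+O(|\zeta|e^{-ct|\xi|^2})$. Furthermore
\[
e^{\zeta\cdot x'}\Pi(\zeta)\widetilde Y(\zeta)
=\Big(\int\ell Y\Big)r+O(|\zeta|\,\|Y\|_{L^2})\qquad\text{in }C^{s-1}(B_0).
\]
Integration in $\xi$ gives the stated expansion of \eqref{main}. The error from
\eqref{split} is admissible, because $\lambda(\theta)\ge0$ implies
$e^{-\theta\cdot y}\le e^{-tI(y/t)}$.

In the other cases take $\theta$ parallel to $y$, of fixed length so small that
$\lambda(\theta)\le c_0|\theta|/2$. Both parts are bounded by
$Ce^{-|\theta||y|+t\lambda(\theta)}\|Y\|_{H^{s-1}}$, which is enough.
\end{proof}

We measure the distance from a constant null vector by the seminorm
\[
\{Y\}(x)=\|Y-(\ell Y(x))\,r\|_{H^{s-1}(B_x)} .
\]
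Since $s-1>n/2+1$, for every real number $\Theta$ we have
\begin{equation}\label{semi}
\{Y\}+|\ell Y-\Theta|\le C[Y-\Theta r],\quad|\nabla Y|\le C\{Y\},\quad
[Y]\le C|\ell Y|+\{Y\}.
\end{equation}
Fix an even function $\chi\in C_c^\infty(B_0)$ with $\chi\ge0$ and $\int\chi=1$.

\begin{lemma}\label{lin}
Let $\beta\ge0$ be small, fix $x$, and suppose that $[Y](y)\le e^{\beta|y-x|}$ for
all $y$. Then, at the point $x$,
\begin{align*}
[e^{tL}Y]&\le Ce^{C\beta^2t},&&t\ge0,\\
|\ell e^{tL}Y-P_t\ell Y|+\{e^{tL}Y\}&\le Ct^{-1/2}e^{C\beta^2t},&&t\ge1 .
\end{align*}
\end{lemma}

\begin{proof}
Write $Y=\int\chi(\cdot-y)Y\,dy$ and apply Lemma \ref{green} to each piece. This
settles the case $t\le1$. For $t\ge1$, $|y|\le c_0t$ and $|y'-y|\le1$, the
expansion of $I$ gives
\[
|g(t,y)-\Gamma(t,y')|+g(t,y)\Big(\frac1{\sqrt t}+\frac{|y|}t\Big)
\le Ct^{-(n+1)/2}e^{-c|y|^2/t}.
\]
The integral of the right-hand side against $e^{\beta|y|}$ is at most
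$Ct^{-1/2}e^{C\beta^2t}$. The pieces with $|y-x|>c_0t$ contribute $O(e^{-ct})$ to
both $e^{tL}Y$ and $P_t\ell Y$. Hence
$[e^{tL}Y-\Theta r](x)\le Ct^{-1/2}e^{C\beta^2t}$ for $\Theta=P_t\ell Y(x)$. As
$|\Theta|\le Ce^{C\beta^2t}$, we conclude by \eqref{semi}.
\end{proof}

\subsection{Propagation of Positivity}

Let $\delta>0$ be small, and set
\[
\tau=\delta^{-2},\qquad T=e^{\tau L},\qquad P=P_\tau .
\]
The constants $c,C$ will not depend on $\delta$; those which do are written
$C_\delta$. We write $z=\ell Z$, and introduce the cone
\[
\mathcal C=\big\{Z\in H^{s-1}_\ul:\ z>0\text{ and }\{Z\}\le\delta z
\text{ on }\R^n\big\}.
\]
For $Z\in\mathcal C$, \eqref{semi} gives
\begin{equation}\label{cone1}
|\nabla z|\le C_0\delta z,\qquad[Z]\le C_0z .
\end{equation}
In particular $z(y)\le e^{C_0\delta|y-x|}z(x)$. By this bound and Lemma \ref{lin},
\begin{equation}\label{cone2}
cz\le Pz\le Cz,\qquad|\ell TZ-Pz|\le C\delta z .
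\end{equation}
Lemma \ref{lin} only gives $\{TZ\}\le C\delta z$, so it does not show that $T$
preserves $\mathcal C$. The next lemma recovers the cone condition by going back a
number of steps which depends on the point.

\begin{lemma}\label{pos}
Let $\delta$ be small enough, let $k\ge1$, and let $Z_j=TZ_{j-1}+R_j$ for
$1\le j\le k$. Assume that $\|Z_0-\frac13r\|_{H^{s-1}_\ul}\le\delta^2$ and that,
for $1\le j\le k$,
\begin{equation}\label{rem}
Z_{j-1}\in\mathcal C,\qquad z_{j-1}\le1,\qquad
|\ell R_j|+\delta^{-1}\{R_j\}\le\sqrt\delta\,z_{j-1}^2 .
\end{equation}
Then $Z_k\in\mathcal C$ and $cz_{k-1}\le z_k\le Cz_{k-1}$.
\end{lemma}

\begin{proof}
We use a large integer $q$, which is chosen before $\delta$. The constants do not
depend on $q$ or $k$. By \eqref{cone2} and \eqref{rem} we have
$|z_j-Pz_{j-1}|\le C\sqrt\delta\,Pz_{j-1}$. Thus $cz_{j-1}\le z_j\le Cz_{j-1}$,
and $0<z_k\le2$. Since $P$ preserves order,
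\begin{equation}\label{heat}
e^{-C\sqrt\delta(j-i)}P^{j-i}z_i\le z_j\le e^{C\sqrt\delta(j-i)}P^{j-i}z_i,
\qquad0\le i\le j\le k .
\end{equation}
As $z_0\ge\frac14$, it follows that $z_k\ge\frac14e^{-C\sqrt\delta k}$. It remains
to prove $\{Z_k\}\le\delta z_k$.

Let $k_0=2q^2(q+3)$. Since $Tr=r$, we can write
\[
Z_k=\tfrac13r+T^k(Z_0-\tfrac13r)+\sum_{j=1}^kT^{k-j}R_j .
\]
If $k\le k_0$, Lemma \ref{lin} with $\beta=0$ gives $\{Z_k\}\le Ck_0\delta^{3/2}$,
while $z_k\ge\frac18$. This suffices for small $\delta$.

Let now $k>k_0$. Fix $x$, and set
\[
z_*=z_k(x),\qquad h=\log(2/z_*),\qquad p=q+\lfloor h/C_1\rfloor,\qquad m=q^2p,
\qquad t=p\tau,
\]
where $C_1\ge1$ is the constant in \eqref{Sigma} below. Since
$0\le h\le3+C\sqrt\delta k$, we have $m\le k$ for small $\delta$. We write
\[
Z_k=e^{tL}Z_{k-p}+\Sigma,\qquad\Sigma=\sum_{j=k-p+1}^kT^{k-j}R_j .
\]

\emph{Step 1: the remainders.} By \eqref{cone1} and $z_{j-1}\le Cz_j$,
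\begin{equation}\label{rough}
z_j(y)\le z_*\,e^{Cp+C_0\delta|y-x|},\qquad k-p\le j<k .
\end{equation}
Therefore $[R_j](y)\le C\sqrt\delta\,z_*^2e^{Cp+2C_0\delta|y-x|}$ for the indices
in $\Sigma$. We apply Lemma \ref{lin} to the terms with $j<k$, whose times lie
between $\delta^{-2}$ and $p\delta^{-2}$, and \eqref{rem} to the last term. At the
point $x$ this gives
\begin{equation}\label{Sigma}
|\ell\Sigma|+\delta^{-1}\{\Sigma\}\le\sqrt\delta\,e^{C_1p}z_*^2 .
\end{equation}
The argument is valid for every $1\le p\le k$, so $C_1$ does not depend on our
choice of $p$. With that choice $e^{C_1p}z_*\le2e^{C_1q}$. Hence, for small
$\delta$,
\begin{equation}\label{step1}
|\ell\Sigma(x)|+\delta^{-1}\{\Sigma\}(x)\le z_*/q .
\end{equation}

\emph{Step 2: a Harnack inequality.} Let $0\le\varphi\le1$. H\"older's inequality
with respect to the measure $\Gamma(t',x-\cdot)$ gives
\[
P_{t'}\varphi(y)\le\big(P_{t'}\varphi(x)\big)^{1-1/q}
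\exp\Big(\frac{q-1}{4t'}(y-x)\cdot Q^{-1}(y-x)\Big).
\]
This is the flat case of Wang's inequality \cite{Wa}; compare Hamilton's gradient
estimate \cite{Ha}. We apply it to $\varphi=z_{k-m}$ with $t'=m\tau$. Comparing the
kernels, we also have $P^{m-p}\varphi\le2^{n/2}P^m\varphi$. Using \eqref{heat}
twice we get
\[
z_{k-p}(y)\le Ce^{C\sqrt\delta m}z_*^{1-1/q}\exp\Big(\frac{C|y-x|^2}{qt}\Big).
\]
Now $z_*^{-1/q}\le e^{h/q}\le e^{C_1p/q}$, and $\sqrt\delta\,m\le p/q$ for small
$\delta$. Thus
\begin{equation}\label{harnack}
z_{k-p}(y)\le Cz_*\exp\Big(\frac Cq\Big(p+\frac{|y-x|^2}t\Big)\Big).
\end{equation}

\emph{Step 3: the linear part.} Define the positive number
\[
\Theta=\int_{|y-x|\le c_0t}g(t,y-x)\,(\chi*z_{k-p})(y)\,dy .
\]
By Lemma \ref{green} and \eqref{cone1},
\begin{align*}
[e^{tL}Z_{k-p}-\Theta r](x)\le{}&C\int_{|y-x|\le c_0t}g(t,y-x)
\Big(\frac1{\sqrt t}+\frac{|y-x|}t\Big)z_{k-p}(y)\,dy\\
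&+C\int_{|y-x|>c_0t}e^{-c|y-x|}z_{k-p}(y)\,dy .
\end{align*}
Note that $t^{-1/2}\le\delta q^{-1/2}$. We distinguish three regions.

For $|y-x|\le\delta q^{-1/4}t$ the factor in parentheses is at most
$2\delta q^{-1/4}$, and $z_{k-p}\le C\chi*z_{k-p}$. This region contributes at most
$C\delta q^{-1/4}\Theta$.

For $\delta q^{-1/4}t\le|y-x|\le c_0t$ we have $p=\delta^2t\le q^{1/2}|y-x|^2/t$.
So the exponent in \eqref{harnack} is at most $Cq^{-1/2}|y-x|^2/t$. For large $q$ it
is absorbed by the bound $g\le Ct^{-n/2}e^{-c|y-x|^2/t}$, and the contribution is
at most $Ct^{-1/2}z_*$.

For $|y-x|>c_0t$ we use \eqref{rough}. Since $t=p/\delta^2$, the contribution is at
most $Cz_*e^{Cp-ct}\le\delta^2z_*$.

Altogether
\[
[e^{tL}Z_{k-p}-\Theta r](x)\le C\delta q^{-1/4}(\Theta+z_*).
\]
By \eqref{semi} and \eqref{step1} we first obtain
$|z_*-\Theta|\le C\delta(\Theta+z_*)+z_*/q$, so that $\Theta\le2z_*$, and then
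\[
\{Z_k\}(x)\le Cq^{-1/4}\delta z_* .
\]
It is enough to fix $q$ so large that $Cq^{-1/4}\le1$.
\end{proof}

\subsection{Proof of the Global Existence Theorem}

We first describe one time step of the nonlinear system.

\begin{lemma}\label{step}
For small $\delta$ there is $\sigma_\delta>0$ with the following property. Let
$|\kappa|\le\sigma\le\sigma_\delta$, and let $0<\mu\le2$ satisfy
$|\nabla\mu|\le C_0\delta\mu$. If
\[
[W(0)]\le C_0\sigma\mu,\qquad[W(0)]_s\le\delta^{-1}\sigma\mu,
\]
then the solution of \eqref{W} exists for $0\le t\le\tau$, and
\[
[W(t)]_s\le C_\delta\sigma\mu,\qquad
[W(t)-e^{tL}W(0)]\le C_\delta\sigma^2\mu^2,\qquad[W(\tau)]_s\le C\sigma\mu .
\]
\end{lemma}

\begin{proof}
Existence and the first bound follow from \eqref{grow}. Since
$[N(W)]\le C[W]_s^2$, Duhamel's formula and Lemma \ref{lin} give the second bound.
Lemma \ref{lin} also gives $[e^{tL}W(0)]\le C\sigma\mu$, hence
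$[W(t)]\le C\sigma\mu$ if $\sigma_\delta$ is small. By \eqref{damp} we conclude
that $[W(\tau)]_s\le C(\delta^{-1}e^{-c\tau}+1)\sigma\mu\le C\sigma\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Fix a small $\delta$. We may assume $U_0\neq0$, and we set
$\sigma=2\delta^{-2}\|U_0\|_{H^s_\ul}$. We use the two equilibria
$\Ub(\mp\sigma/3)$ as barriers, and mark the corresponding objects by $\pm$. Let
\[
Z_k^\pm=\pm\sigma^{-1}W^\pm(k\tau).
\]
For small $\sigma$ we have $\|Z_0^\pm-\frac13r^\pm\|_{H^s_\ul}\le\delta^2$. We claim
that, for every $k$, the solution exists on $[0,k\tau]$ and
\begin{equation}\label{ind}
Z_k^\pm\in\mathcal C^\pm,\qquad z_k^\pm\le1,\qquad
[Z_k^\pm]_s\le\delta^{-1}z_k^\pm .
\end{equation}
This is clear for $k=0$. Assume it up to $k-1$. Lemma \ref{step}, with
$\mu=z_{k-1}^\pm$, extends the solution to time $k\tau$ and gives
\[
[Z_k^\pm-T^\pm Z_{k-1}^\pm]\le C_\delta\sigma(z^\pm_{k-1})^2,\qquad
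[Z_k^\pm]_s\le Cz_{k-1}^\pm .
\]
So \eqref{rem} holds for small $\sigma$. By Lemma \ref{pos},
$Z_k^\pm\in\mathcal C^\pm$ and $[Z_k^\pm]_s\le Cz_k^\pm\le\delta^{-1}z_k^\pm$.

It remains to check the upper bound. We have $|U(k\tau)|\le C\sigma$, and the
vectors $\ell^\pm$ differ by $O(\sigma)$ from the vector $\ell$ at $\kappa=0$. Hence
\[
z_k^+(x-\gamma^+k\tau)+z_k^-(x-\gamma^-k\tau)
=\frac{\ell\big(\Ub(\sigma/3)-\Ub(-\sigma/3)\big)}\sigma+O(\sigma)
=\frac23+O(\sigma)\le1 .
\]
Both terms on the left are positive, so each is at most $1$. This proves
\eqref{ind}. Finally, Lemma \ref{step} gives
$\|U(t)\|_{H^s_\ul}\le C_\delta\sigma$ for all $t\ge0$.
\end{proof}

\section{Asymptotic Behavior as $\eps\to0$}

We now assume (H4) as well. Then the first coordinate is a left null vector of
$G'(\Ub)$. Since the eigenvalue $0$ is simple, we can parametrize the equilibria so
that the first component of $\Ub(\kappa)$ is $\kappa$, and then $\ell U=u$. Let
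$f=F\circ\Ub$, extended smoothly to $\R$, and
\[
f_\kappa(u)=\sgn(u-\kappa)\,(f(u)-f(\kappa)).
\]
We recall DiPerna's theorem \cite{DP}, in the form for bounded data given in
\cite{Ch}. Let $u_0\in L^\infty$, and let $\langle\cdot\rangle$ denote the average
with respect to a Young measure with uniformly bounded support. Suppose that
\begin{equation}\label{mv}
\int_0^\infty\!\!\int\Big(\langle|\cdot-\kappa|\rangle\,\partial_t\varphi
+\langle f_\kappa\rangle\cdot\nabla\varphi\Big)dx\,dt
+\int|u_0-\kappa|\,\varphi(0,x)\,dx\ge0
\end{equation}
for all $\kappa\in\R$ and all $0\le\varphi\in C_c^\infty([0,\infty)\times\R^n)$.
Then the measure is the Dirac mass at the Kruzhkov solution of \eqref{scl} with
datum $u_0$.

\begin{theorem}\label{limit}
Assume (H1)--(H4). There are $\sigma_1,C>0$ with the following property. Let
\[
\sum_{|\alpha|\le s}\eps^{|\alpha|}\|\partial^\alpha U_0^\eps\|_{L^\infty}
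\le\sigma_1,\qquad U_0^\eps\to U_0\ \text{ in }L^1_\loc(\R^n)\ \text{ as }\eps\to0 .
\]
Then \eqref{sys} has a global classical solution $U^\eps$ with datum $U_0^\eps$, and
$|U^\eps|\le C\sigma_1$. Moreover
\[
U^\eps\to\Ub(u)\quad\text{in }L^1_\loc([0,\infty)\times\R^n),
\]
where $u$ is the Kruzhkov solution of \eqref{scl} whose datum $u_0$ is the first
component of $U_0$.
\end{theorem}

The hypothesis is met by every datum which is small in $L^\infty$, after
mollification at the scale $\eps$. For small $\eps$ it is also met by a fixed datum
in $W^{s,\infty}$ with small amplitude and arbitrarily large derivatives. The proof
gives no rate of convergence.

\subsection{Approximate Entropy Inequalities}

Let $\eps=1$ again, let $t_k=k\tau$, and let $\overline\gamma$ be a bound for
$|\gamma|$, uniform in $\kappa$. For $t\in[t_{k-1},t_k)$ we set
$\widehat u(t,x)=u(t_{k-1},x)$ and
\[
\omega(t,x)=\sup\big\{|U(t',x')-\Ub(\widehat u(t,x))|:\
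t'\in[t_{k-1},t_k],\ |x'-x|\le\overline\gamma\tau\big\}.
\]

\begin{prop}\label{entropy}
There are $\tau,\kappa_0,c,C>0$ such that the following holds for every solution of
Theorem \ref{global} with sufficiently small datum. We have $|u|\le\kappa_0$. For
each $|\kappa|\le\kappa_0$ there are functions $\eta,d\ge0$ and a vector field
$\Psi$, bounded by $C$, with $\eta$ Lipschitz, such that
\begin{align}
&\partial_t\eta+\nabla\cdot\Psi\le-c\,d^2,\label{ea}\\
&\big|\eta-|u-\kappa|\big|+|\Psi-f_\kappa(u)|\le C(d+\omega),\label{eb}\\
&\omega\le C(|\widehat u-\kappa|+d),\label{ec}\\
&\eta(t_{k-1},x)\le|u(t_{k-1},x)-\kappa|+Cd(t,x)\quad\text{for }
t\in[t_{k-1},t_k).\label{ed}
\end{align}
\end{prop}

\begin{proof}
We fix a small $\delta$, and then $\sigma\le\sigma_\delta$, small in terms of
$\delta$. By Theorem \ref{global} we can take $\kappa_0\le\sigma$ and the datum so
small that $|u|\le\kappa_0$ and $\|W(t)\|_{H^s_\ul}\le\delta^2\sigma$, for all $t$
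and all $|\kappa|\le\kappa_0$. Let $Y_k=W(t_k)/\sigma$ and $y_k=\ell Y_k$.

By (H4), $\partial_t\ell W+\nabla\cdot\Phi(W)=0$ with
$\Phi(W)=F(\Ub+W)-F(\Ub)-\gamma\,\ell W$. Define
\begin{align*}
H_k&=\frac1\sigma\int_{t_{k-1}}^{t_k}\Phi(W)\,dt,&
JZ&=\int_0^\tau\Phi'(0)e^{tL}Z\,dt,\\
X_k&=Y_k-TY_{k-1},& e_k&=H_k-JY_{k-1}.
\end{align*}
Then $y_k=y_{k-1}-\nabla\cdot H_k$ and $\ell TZ=z-\nabla\cdot JZ$. Consequently
$\ell X_k=-\nabla\cdot e_k$.

\emph{Step 1: splitting into positive parts.} We construct $Z_k^\pm$ such that,
with $\mu_k=z_k^++z_k^-$,
\begin{equation}\label{ind2}
Y_k=Z_k^+-Z_k^-,\qquad Z_k^\pm\in\mathcal C,\qquad z_k^\pm\le1,\qquad
[Y_k]_s\le\delta^{-1}\mu_k .
\end{equation}
Here both signs refer to the same equilibrium $\Ub(\kappa)$. We also write
$d_k=\min\{z_k^+,z_k^-\}$. Start with $Z_0^-=\frac13r$ and $Z_0^+=\frac13r+Y_0$,
and assume \eqref{ind2} up to $k-1$. Lemma \ref{step} applies with $\mu=\mu_{k-1}$
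and gives
\begin{equation}\label{Xe}
[X_k]+[e_k]\le C_\delta\sigma\mu_{k-1}^2,\qquad[Y_k]_s\le C\mu_{k-1}.
\end{equation}
Let $w^\pm=\chi*z_{k-1}^\pm$ and
\[
b^\pm=\frac{(w^\pm)^2}{(w^+)^2+(w^-)^2},\qquad
\rho_k=\delta^{3/4}\frac{(w^+w^-)^2}{(w^+)^2+(w^-)^2}.
\]
We give most of the nonlinear term to the larger of the two parts, and we remove
the mass $\rho_k$ from both:
\begin{equation}\label{def}
Z_k^\pm=TZ_{k-1}^\pm\pm\big(b^\pm X_k-(e_k\cdot\nabla b^\pm)\,r\big)-\rho_k\,r .
\end{equation}
Since $b^++b^-=1$, we have $Z_k^+-Z_k^-=Y_k$.

By \eqref{cone1}, $w^\pm$ is comparable to $z_{k-1}^\pm$, and
$|\partial^\alpha w^\pm|\le C\delta w^\pm$ for $1\le|\alpha|\le s$. The last
property passes to sums, products and quotients of positive functions, hence to
$b^\pm$ and $\rho_k$. Moreover
\[
b^\pm\le C(z^\pm_{k-1}/\mu_{k-1})^2,\qquad
c\delta^{3/4}d_{k-1}^2\le\rho_k\le C\delta^{3/4}d_{k-1}^2 .
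\]
Together with \eqref{Xe} this gives
\[
\big[b^\pm X_k-(e_k\cdot\nabla b^\pm)r\big]\le C_\delta\sigma(z_{k-1}^\pm)^2,
\qquad\rho_k+\delta^{-1}\{\rho_kr\}\le C\delta^{3/4}(z_{k-1}^\pm)^2 .
\]
So \eqref{rem} holds for each sign. Lemma \ref{pos} shows that
$Z_k^\pm\in\mathcal C$ and that $z_k^\pm$ is comparable to $z_{k-1}^\pm$. Then
$[Y_k]_s\le C\mu_k\le\delta^{-1}\mu_k$ by \eqref{Xe}.

To prove $z_k^\pm\le1$, we use \eqref{cone2} to get, for small $\sigma$,
\[
z_k^\pm\le Pz_{k-1}^\pm+C\delta-c\delta^{3/4}d_{k-1}^2 .
\]
Where $Pz_{k-1}^\pm\le\frac12$ this is less than $1$. Elsewhere $z_{k-1}^\pm\ge c$
by \eqref{cone2}. Since $|z_{k-1}^+-z_{k-1}^-|=|y_{k-1}|\le C\delta^2$, we then
have $d_{k-1}\ge c/2$, and $z_k^\pm\le1+C\delta-c\delta^{3/4}\le1$. This proves
\eqref{ind2}. From now on the constants may depend on $\delta$ and $\sigma$.

\emph{Step 2: the balance law.} Applying $\ell$ to \eqref{def} and adding the two
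equations, we find
\begin{equation}\label{bal}
\mu_k-\mu_{k-1}+\nabla\cdot\Psi_k=-2\rho_k,\qquad
\Psi_k=J(Z_{k-1}^++Z_{k-1}^-)+(b^+-b^-)e_k .
\end{equation}
For $t\in[t_{k-1},t_k)$ define, at the point $(t,x+\gamma t)$,
\begin{gather*}
\eta=\frac\sigma\tau\big((t_k-t)\mu_{k-1}(x)+(t-t_{k-1})\mu_k(x)\big),\\
\Psi=\frac\sigma\tau\Psi_k(x)+\gamma\eta,\qquad d=d_{k-1}(x).
\end{gather*}
These functions are bounded, and \eqref{ea} follows from \eqref{bal}.

Next, $\mu_k=|y_k|+2d_k$ and $d_k\le Cd_{k-1}$. The flux can be written in two ways:
\[
\Psi_k=H_k+2JZ_{k-1}^--2b^-e_k=-H_k+2JZ_{k-1}^++2b^+e_k .
\]
Here $|JZ_{k-1}^\pm|+|b^\pm e_k|\le Cz_{k-1}^\pm$, by Lemma \ref{lin} and
\eqref{Xe}. Choosing at each point the formula with the smaller part, or their mean
where $y_{k-1}=0$, we obtain
\[
\Psi_k=\sgn(y_{k-1})H_k+O(d_{k-1}).
\]
Let $u'=u(t_{k-1},x+\gamma t_{k-1})$, so that $\sigma y_{k-1}(x)=u'-\kappa$, and
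evaluate $\omega$ at $(t,x+\gamma t)$. Along the segment $(t',x+\gamma t')$,
$t'\in[t_{k-1},t_k]$, we have $U=\Ub(u')+O(\omega)$. Therefore
\[
\eta=|u'-\kappa|+O(d+\omega),\qquad
\frac\sigma\tau H_k=f(u')-f(\kappa)-\gamma(u'-\kappa)+O(\omega),
\]
and $\Psi=f_\kappa(u')+O(d+\omega)$. Since $f_\kappa$ is Lipschitz and
$u=u'+O(\omega)$, this is \eqref{eb}.

Finally, $\mu_{k-1}$ and $d_{k-1}$ change by bounded factors over bounded
distances. For $t\in[t_{k-1},t_k)$ we thus have
\[
\eta(t_{k-1},x)=\sigma\mu_{k-1}(x-\gamma t_{k-1})
\le|\widehat u(t,x)-\kappa|+Cd(t,x),
\]
which is \eqref{ed}. By Lemma \ref{step},
$|U(t',x')-\Ub(\kappa)|\le C\mu_{k-1}(x-\gamma t_{k-1})$ at all the points which
enter the definition of $\omega(t,x)$. This gives \eqref{ec}.
\end{proof}

\subsection{Proof of the Convergence Theorem}

\begin{proof}[Proof of Theorem \ref{limit}]
The data $U_0^\eps(\eps\,\cdot)$ have $H^s_\ul$ norm at most $C\sigma_1$. Theorem
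\ref{global} gives existence and the uniform bound, and Proposition \ref{entropy}
applies to $U^\eps(\eps t,\eps x)$. We return to the original variables, and add a
superscript $\eps$ to all the functions. Inequality \eqref{ea} becomes
\begin{equation}\label{eaeps}
\partial_t\eta^\eps+\nabla\cdot\Psi^\eps\le-\frac c\eps(d^\eps)^2 .
\end{equation}
Since $\eta^\eps$ and $\Psi^\eps$ are bounded, for every $t_*$ and every ball
$\Omega$ we get
\begin{equation}\label{dsmall}
\int_0^{t_*}\!\!\int_\Omega(d^\eps)^2\,dx\,dt\le C(t_*,\Omega)\,\eps .
\end{equation}
Let $\kappa$ run through a finite $h$-net of $[-\kappa_0,\kappa_0]$. Then
\eqref{ec} gives $\omega^\eps\le Ch+C\sum_\kappa d^\eps_\kappa$. As $h>0$ is
arbitrary, $\omega^\eps\to0$ in $L^1_\loc$. In particular
$U^\eps-\Ub(u^\eps)\to0$ in $L^1_\loc$.

We turn to the initial layer. For each fixed $k$,
\begin{equation}\label{layer}
u^\eps(\eps t_k,\cdot)\to u_0\quad\text{in }L^1_\loc(\R^n).
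\end{equation}
Indeed, weak convergence follows from (H4). To get compactness, apply \eqref{diff}
to the rescaled solution and to its translates. With $\psi=e^{-|x|}$ and
$\eps\le1$, it reads
\[
\|\psi\,(U^\eps(\eps t_k,\cdot+y)-U^\eps(\eps t_k,\cdot))\|_{L^2}
\le Ce^{Ct_k}\|\psi\,(U_0^\eps(\cdot+y)-U_0^\eps)\|_{L^2}.
\]
The right-hand side tends to zero with $y$, uniformly along any sequence
$\eps\to0$, and the Kolmogorov-Riesz theorem applies.

Take a sequence along which $u^\eps$ generates a Young measure. Fix
$|\kappa|\le\kappa_0$, a test function $\varphi\ge0$ with spatial support in a ball
$\Omega$, and a large integer $m$. By \eqref{dsmall} there is a time
$t\in(0,\eps t_m)$ with $\int_\Omega d^\eps(t)^2dx\le C/m$. Along a subsequence
these times lie in $[\eps t_k,\eps t_{k+1})$ for a fixed $k<m$. By \eqref{eaeps},
\[
\int_{\eps t_k}^\infty\!\int\big(\eta^\eps\partial_t\varphi
+\Psi^\eps\cdot\nabla\varphi\big)\,dx\,dt
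+\int(\eta^\eps\varphi)(\eps t_k,x)\,dx\ge0 .
\]
By \eqref{eb}, the first integral converges to the first integral of \eqref{mv}.
By \eqref{ed} and \eqref{layer}, the upper limit of the second is at most
$\int|u_0-\kappa|\varphi(0,x)\,dx+Cm^{-1/2}$. Letting $m\to\infty$ we obtain
\eqref{mv} for $|\kappa|\le\kappa_0$. For the other values of $\kappa$ it follows
from the cases $\kappa=\pm\kappa_0$, because $|u^\eps|\le\kappa_0$.

So the Young measure is the Dirac mass at the Kruzhkov solution $u$. Hence the whole
family $u^\eps$ converges to $u$ in $L^1_\loc$, and $U^\eps\to\Ub(u)$.
\end{proof}

\subsection{The Jin-Xin Model with Large Data}

By Lemma \ref{models}, Theorem \ref{limit} applies to \eqref{JX} near every state
where $|f'|<\Lambda$. If the relaxation speed is large, the amplitude is
unrestricted. This is the multidimensional counterpart of the theorem of \cite{Na1}.

\begin{theorem}\label{JXthm}
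Let $n\ge1$, $f\in C^\infty(\R,\R^n)$ and $M>0$. There is $\Lambda_0$ such that the
following holds for every $\Lambda\ge\Lambda_0$. Let
\[
\sum_{|\alpha|\le s}(\Lambda\eps)^{|\alpha|}
\|\partial^\alpha(u_0^\eps,v_0^\eps)\|_{L^\infty}\le M,\qquad
(u_0^\eps,v_0^\eps)\to(u_0,v_0)\ \text{ in }L^1_\loc .
\]
Then the solutions $(u^\eps,v^\eps)$ of \eqref{JX} are global, and bounded
uniformly in $t$, $x$ and $\eps$. They converge in $L^1_\loc$ to $(u,f(u))$, where
$u$ is the Kruzhkov solution of $\partial_tu+\nabla\cdot f(u)=0$ with datum $u_0$.
\end{theorem}

\begin{proof}
Subtracting a constant from $v$ and increasing $M$, we may assume $f(0)=0$.
Consider \eqref{JX} with speed $1$ and zero flux. By Lemma \ref{models} and Remark
\ref{unif}, Theorem \ref{limit} holds with one threshold $\sigma_1$ for speed $1$
and for all fluxes which vanish at $0$ and are small in $C^{s+2}([-1,1])$. Let
$\sigma=\sigma_1/M$. The functions
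\[
\sigma\,u^\eps(t,\Lambda x),\qquad\sigma\Lambda^{-1}v^\eps(t,\Lambda x)
\]
solve \eqref{JX} with speed $1$ and flux $\sigma\Lambda^{-1}f(\cdot/\sigma)$. This
flux is as small as required when $\Lambda$ is large, and for $\Lambda\ge1$ the data
satisfy the hypothesis of Theorem \ref{limit}.
\end{proof}

\begin{rmk}
When $n\ge2$, Theorem \ref{global} does not extend to two conservation laws. Take
\eqref{JX} with $u\in\R^2$, $\Lambda$ large and $f_j(u)=M_ju$, where the symmetric
matrices $M_j$ do not commute. Assumptions (H1) and (H3) hold as in Lemma
\ref{models}. Suppose that the bound of Theorem \ref{global} were true. Applying it
to $(u_0(\eps x),0)$, with $u_0\in C_c^\infty$, and passing to the weak limit, we
would get $\|u(t)\|_{L^\infty}\le C\|u_0\|_{L^\infty}$ for the system
$\partial_tu+\sum_jM_j\partial_{x_j}u=0$. By a theorem of Brenner \cite{Br}, this
estimate holds only if the $M_j$ commute.
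\end{rmk}

\end{document}
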